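# Cohen–Macaulay rings of finite representation type are almost Gorenstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goto, Takahashi and Taniguchi proved that complete local rings of finite Cohen–Macaulay type are almost Gorenstein in dimensions one and two, in characteristic zero. We prove this in every dimension and every characteristic, for all Cohen–Macaulay local rings with a canonical module and an infinite residue field. In dimension at least two, we also show that finite Cohen–Macaulay type implies minimal multiplicity and pseudo-rationality. The same method shows that a Gorenstein local ring of countable Cohen–Macaulay type with uncountable residue field is a hypersurface.

## 1. Introduction

Throughout, $(R,\mathfrak m,k)$ is a Cohen–Macaulay (CM) local ring of dimension $d$.

- $R$ has *finite* (respectively *countable*) *CM type* if it has finitely (respectively countably) many indecomposable maximal CM modules up to isomorphism.
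- $R$ is *almost Gorenstein* if it has a canonical module $\omega_R$ and there is an exact sequence $0\to R\to\omega_R\to U\to0$ with $\mu(U)=e(U)$ [GTT]. Here $\mu$ is the minimal number of generators and $e$ is the multiplicity.
- $R$ has *minimal multiplicity* if $e(R)=\operatorname{edim}R-d+1$.

We write $\overline I$ for the integral closure of an ideal $I$, and $\Omega^jM$ for the $j$-th syzygy in a minimal free resolution of $M$. The Auslander transpose is denoted by $\operatorname{Tr}$, and $\operatorname{add}G$ is the class of direct summands of finite direct sums of copies of $G$.

### Previous results

The paper [GTT] culminates in the theorem that a complete ring $R$ of finite CM type is almost Gorenstein in the following two cases.

- $d=1$ and $k$ is algebraically closed of characteristic $0$ [GTT, Theorem 12.1]. The proof examines the overrings of the ADE curve singularities.
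- $d=2$ and $R$ contains a field of characteristic $0$ [GTT, Corollary 11.5]. This is deduced from the theorem that two-dimensional rational singularities are almost Gorenstein [GTT, Corollary 11.4].

Okuma, Watanabe and Yoshida [OWY] later proved that two-dimensional elliptic singularities are also almost Gorenstein.

For $d\ge3$ there is no classification of local rings of finite CM type. They have isolated singularities [A, HL], and so do their completions [DKLO]. The Gorenstein ones are hypersurfaces [H].

More is known for standard graded rings. Eisenbud and Herzog [EH] classified those of finite CM type over an algebraically closed field of characteristic $0$. Those of dimension at least two have minimal multiplicity, and the same has been conjectured for local rings (see [LW, Chapter 7]). Rationality was proved for surfaces and for standard graded rings in [DITV, Corollary 3.3 and Theorem 3.11], under the hypothesis that a noncommutative resolution exists and some further assumptions.

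For countable type, Stone [S] obtained partial classifications of graded rings. Huneke and Vraciu [HV] related countable type to a different notion, for Artinian rings, that is also called almost Gorenstein.

### New results

**Theorem A.** *Let $R$ be a CM local ring of finite CM type, of any dimension and any characteristic.*

1. *If $k$ is infinite and $R$ has a canonical module, then $R$ is almost Gorenstein.*
2. *If $d\ge2$, then $R$ has minimal multiplicity and $\widehat R$ is pseudo-rational. In particular, if $d\ge 2$ and $R$ contains $\mathbb Q$, then $\widehat R$ is a rational singularity.*

For $d\ge2$, much weaker hypotheses suffice.

**Definition.** The ring $R$ has *finite syzygy type* if there are $j\ge0$ and a finitely generated module $G$ such that $\Omega^jC\in\operatorname{add}G$ for every module $C$ of finite length (compare [DKLO]).

The ring $R$ is *syzygy-discrete* if $k$ is infinite and, for every $\ell$, there is $j\ge d$ such that the modules $\Omega^jC$ with $\operatorname{length}C\le\ell$ fall into fewer than $|k|$ isomorphism classes.

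Since $d$-th syzygies are maximal CM, finite CM type implies finite syzygy type. Likewise, a ring of countable CM type with uncountable residue field is syzygy-discrete.

**Theorem B.** *Let $d\ge2$, and suppose that $R$ has finite syzygy type or is syzygy-discrete.*

1. *Every parameter ideal $Q$ satisfies $\overline{Q^d}:\mathfrak m^{d-2}\subseteq Q$.*
2. *$\widehat R$ is reduced, and $R$ has minimal multiplicity.*
3. *If $k$ is infinite and $R$ has a canonical module, then $R$ is almost Gorenstein.*
4. *If $\widehat R$ has an isolated singularity, then $\widehat R$ is pseudo-rational. This hypothesis is automatic if $R$ has finite syzygy type.*

Excellent henselian rational surface singularities with algebraically closed residue field have finite syzygy type [DITV, Corollary 3.3]. So Theorem B also contains [GTT, Corollary 11.4] for these rings. It does not cover the elliptic singularities of [OWY].

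**Corollary C.** *A Gorenstein local ring of countable CM type with uncountable residue field is a hypersurface.*

This proves the conjecture recorded in [S, §6] for uncountable residue fields.

### Method

As in [EH], we test representation type on syzygies of modules of finite length, and we compare minimal resolutions with Koszul complexes. The new ingredient is Proposition 2.1, which replaces the degree arguments available for graded rings. It turns the absence of torsion in one Tor module into a bound on the conductor of a curve section of $R$. If there are few syzygy modules, the curve can be chosen in general position with respect to all of them, and the bound applies.

We use two basic results of [GTT].

- **(G1)** If $f\in\mathfrak m$ is a nonzerodivisor, $R$ has a canonical module, and $R/(f)$ is almost Gorenstein, then so is $R$ [GTT, Theorem 3.7(1)].
- **(G2)** If $k$ is infinite, $R$ has a canonical module, and $\widehat R$ is almost Gorenstein, then so is $R$ [GTT, Theorem 3.9].

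## 2. A conductor bound

In Sections 2–4 we assume $d\ge2$ and put $n=d-1$. We write $K(\mathbf u;M)$ for the Koszul complex and $H_i(\mathbf u;M)$ for its homology.

Let $x,y_1,\dots,y_n$ be a system of parameters of $R$, and put $R'=R/(\mathbf y)$. Let $B$ be a commutative $R$-algebra containing elements $u_1,\dots,u_n$ with $y_i=xu_i$, and put $V=B/(\mathbf u)$. Consider the following conditions.

- **(a)** $H_i(\mathbf u;B)=0$ for $i>0$, and $x$ is a nonzerodivisor on $B$ and on $V$.
- **(b)** $V$ is a finitely generated $R$-module, and $R'_x\to V_x$ is an isomorphism.

Since $x$ is a nonzerodivisor on $R'$, condition (b) gives $R'\subseteq V$.

**Proposition 2.1.** *Assume* (a) *and* (b). *Suppose that, for some $j\ge n$, no nonzero element of the $B$-module*
$$\operatorname{Tor}^R_{j+1-n}(\operatorname{Tr}\Omega^j_RV,\;B)$$
*is annihilated by the ideal $(\mathbf u)$. If $x=vw$ with $v,w\in B$ and $\mathfrak mB\subseteq wB$, then*
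$$xv^{\,n-1}V\subseteq R'.$$

*Proof.* Let $(F,\partial)$ be the minimal $R$-free resolution of $V$. For an $R$-module $Y$, restriction along $R'\subseteq V$ gives a natural map
$$\rho_Y:\operatorname{Ext}^n_R(V,Y)\longrightarrow\operatorname{Ext}^n_R(R',Y)=Y/(\mathbf y)Y,$$
where the identification uses the resolution $K(\mathbf y;R)$ of $R'$.

**Step 1.** *There is $\gamma\in\operatorname{Ext}^n_R(V,B)$ with $(\mathbf u)\gamma=0$ whose image $\bar\gamma\in\operatorname{Ext}^n_R(V,V)$ satisfies $\rho_V(\bar\gamma)=xv^{n-1}$.*

Since $w$ divides $x$, it is a nonzerodivisor on $B$ and on $V$. Since $F$ is minimal, we can write $\partial=w\partial'$ on $F\otimes_RB$. Cancelling $w$ shows that $\partial'\partial'=0$, and that the augmentation $F_0\otimes_RB\to V$ vanishes on the image of $\partial'_1$.

The Koszul complex $(K(\mathbf u;B),\delta)$ resolves $V$. The comparison theorem therefore gives a chain map
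$$\psi:(F\otimes_RB,\partial')\longrightarrow K(\mathbf u;B)$$
over the identity of $V$. Put
$$g=w\psi_n|_{F_n}:F_n\longrightarrow K_n(\mathbf u;B)=B.$$
Since $K_{n+1}(\mathbf u;B)=0$, we have $g\partial_{n+1}=0$. Let $\gamma$ be the class of the cocycle $g$. We have
$$\delta_ng=\psi_{n-1}\partial_n,$$
and the entries of $\delta_n$ are $\pm u_1,\dots,\pm u_n$. Thus each $u_ig$ is a coboundary, and $(\mathbf u)\gamma=0$.

The maps $\varphi_i=w^i\psi_i|_{F_i}$ form an $R$-linear chain map $\varphi:(F,\partial)\to K(\mathbf u;B)$ over the identity of $V$, with $\varphi_n=w^{n-1}g$. Let $\iota:K(\mathbf y;R)\to F$ lift the inclusion $R'\subseteq V$. Then $\varphi\iota$ also lifts this inclusion. So does the chain map
$$K(\mathbf y;R)\longrightarrow K(\mathbf u;B),\qquad e_I\longmapsto x^{|I|}e_I.$$
These two lifts are homotopic, so in degree $n$ they agree modulo $(\mathbf y)B$. Hence $w^{n-1}\rho_V(\bar\gamma)=x^n$ in $V$. Cancelling $w^{n-1}$ gives $\rho_V(\bar\gamma)=xv^{n-1}$.

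**Step 2.** *Lifting the multiples of $\bar\gamma$.*

Write $(-)^*=\operatorname{Hom}_R(-,R)$. Let $P$ be the complex $F_0^*\to\dots\to F_{j+1}^*$, in cohomological degrees $0,\dots,j+1$. Its top cohomology is $X=\operatorname{Tr}\Omega^jV$. Put
$$T=\tau^{\le j}P\simeq\tau^{\le j}\mathbf R\!\operatorname{Hom}_R(V,R).$$
There is an exact triangle $T\to P\to X[-j-1]\to T[1]$. Since $n\le j$, it gives an exact sequence
$$H^n(T\otimes_R^{\mathbf L}Y)\xrightarrow{\ \theta_Y\ }\operatorname{Ext}^n_R(V,Y)\longrightarrow\operatorname{Tor}^R_{j+1-n}(X,Y),$$
natural in the $R$-module $Y$. For $Y=B$, the second map is $B$-linear by naturality. By Step 1 and our hypothesis, it sends $\gamma$ to zero. Thus $B\gamma\subseteq\operatorname{im}\theta_B$. Naturality for the surjection $B\to V$ gives
$$V\bar\gamma\subseteq\operatorname{im}\theta_V,\tag{2.1}$$
where $V$ acts through the second argument of Ext.

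**Step 3.** *The image of $\rho_V\theta_V$ is contained in $R'$.*

Put $H=H^n(T\otimes_R^{\mathbf L}V)$. Let $I$ be an injective resolution of $R$, so that $T\simeq\tau^{\le j}\operatorname{Hom}_R(V,I)$. Since $(\mathbf y)V=0$, evaluation gives a chain map
$$\bigl(\tau^{\le j}\operatorname{Hom}_R(V,I)\bigr)\otimes_RV\longrightarrow(0:_I\mathbf y)=\operatorname{Hom}_R(R',I).$$
Precompose it with the natural map from the derived tensor product and take $H^n$. We obtain an $R$-linear map
$$\varepsilon:H\longrightarrow\operatorname{Ext}^n_R(R',R)=R'\subseteq V.$$
We claim that $\varepsilon=\rho_V\theta_V$.

Let $\eta:\operatorname{Ext}^n_R(V,R)=H^n(T)\to H$ be induced by $R\to V$. The map $\varepsilon\eta$ is induced by evaluation at $1\in V$, so it is $\rho_R$ followed by the inclusion $R'\subseteq V$. By naturality, $\rho_V\theta_V\eta$ is the same map.

Since $V_x=R'_x$ and $\mathbf y$ is a regular sequence, we have $T_x\simeq R'_x[-n]$. Hence $\eta_x$ is the isomorphism $R'_x\to R'_x\otimes_{R_x}R'_x$. It follows that $\varepsilon$ and $\rho_V\theta_V$ agree after inverting $x$. As $x$ is a nonzerodivisor on $V$, they agree.

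Combining Step 1, (2.1) and Step 3, we obtain $xv^{n-1}V=\rho_V(V\bar\gamma)\subseteq R'$. ∎

## 3. General curve sections

Assume that $k$ is infinite. Let $Q=(x,x_1,\dots,x_n)$ be a parameter ideal, and put
$$A=R[x_1/x,\dots,x_n/x]\subseteq R_x.$$
Since the generators of $Q$ form a regular sequence,
$$A\cong R[z_1,\dots,z_n]/(xz_1-x_1,\dots,xz_n-x_n).$$
In particular, $A/xA=(R/Q)[\mathbf z]$ and $A/\mathfrak mA=k[\mathbf z]$.

Let $S$ be a ring with $A\subseteq S\subseteq R_x$ that is finite as an $A$-module. For $c\in k^n$, choose lifts $\tilde c_i\in R$ and set
$$u_i=x_i/x-\tilde c_i,\qquad y_i=x_i-\tilde c_ix,\qquad\mathfrak n_c=(\mathfrak m,\mathbf u)A,$$
$$R'=R/(\mathbf y),\qquad B=S\otimes_AA_{\mathfrak n_c},\qquad V=S/(\mathbf u)S.$$
Then $Q=(x,\mathbf y)$ and $A/(\mathbf u)=R'$. The ring $A/(\mathbf u)$ is local with maximal ideal $\mathfrak n_c/(\mathbf u)$, so $V=B/(\mathbf u)B$. Since $S$ is finite over $A$ and $S_x=R_x$, condition (b) holds for every $c$.

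**Lemma 3.1.** *Let $N$ be a finitely generated $A$-module with $N_x=0$. There is a nonzero polynomial $f_N\in k[\mathbf z]$ such that $H_i(\mathbf u;N)=0$ for all $i>0$ whenever $f_N(c)\ne0$. For such $c$ we have in particular $(0:_N\mathbf u)=0$.*

*Proof.* A power of $\mathfrak m$ annihilates $N$, because $QA=xA$. So $N$ has a finite filtration whose factors $\mathfrak m^sN/\mathfrak m^{s+1}N$ are finitely generated $k[\mathbf z]$-modules. By generic freeness, all the factors become free after inverting some $f_N\neq0$.

The Koszul homology of each factor is supported at the point $c$. If $f_N(c)\ne0$, it can therefore be computed after inverting $f_N$. It vanishes in positive degrees, because $z_1-c_1,\dots,z_n-c_n$ is a regular sequence. The long exact sequences give the assertion for $N$.

Finally, $(0:_N\mathbf u)=H_n(\mathbf u;N)$ and $n\ge1$. ∎

We also need the fact that fewer than $|k|$ nonzero polynomials in $k[\mathbf z]$ have a common non-zero in $k^n$. Indeed, each polynomial vanishes identically on $z_1=c_1$ for only finitely many $c_1$. Choose $c_1$ outside the union of these finite sets, and use induction on $n$.

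**Proposition 3.2.** *Suppose that $R$ is syzygy-discrete. Given $S$ as above and $0\ne f\in k[\mathbf z]$, there is $c\in k^n$ with $f(c)\ne0$ such that* (a) *and* (b) *hold and*
$$xv^{\,n-1}V\subseteq R'\quad\text{whenever $x=vw$ in $B$ and $\mathfrak mB\subseteq wB$.}$$

*Proof.* Suppose that the $A$-module $S/A$ has $b$ generators and is annihilated by $x^t$. For every $c$, the module
$$C_c=\operatorname{coker}(R'\to V)=(S/A)\otimes_AA/(\mathbf u)$$
is a quotient of $(R'/x^tR')^b$. Its length is thus at most $\ell=bt\cdot\operatorname{length}(R/Q)$, a bound independent of $c$.

Choose $j\ge d$ for this $\ell$ as in the definition of syzygy-discreteness. Let $\mathcal G$ be a set of representatives for the modules $\Omega^jC$ with $\operatorname{length}C\le\ell$, so that $|\mathcal G|<|k|$. For $G\in\mathcal G$ put
$$N_G=\operatorname{Tor}^R_{j+1-n}(\operatorname{Tr}G,S).$$
This is a finitely generated $A$-module. The module $G_x$ is projective, hence so is $(\operatorname{Tr}G)_x$, and therefore $(N_G)_x=0$.

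Choose $c$ at which $f$, $f_{S/xS}$ and all the $f_{N_G}$ are nonzero.

Consider the long exact Koszul sequence of $0\to S\xrightarrow{x}S\to S/xS\to0$. By Lemma 3.1, multiplication by $x$ is injective on $V$ and surjective on $H_i(\mathbf u;S)$ for $i>0$. The latter modules are finitely generated over the local ring $R'$, so they vanish by Nakayama's lemma. This proves (a).

We now have an exact sequence $0\to R'\to V\to C_c\to0$, and $\operatorname{pd}_RR'=n<j$. Thus $\Omega^jV$ agrees up to free summands with $\Omega^jC_c$, which is isomorphic to some $G\in\mathcal G$. Consequently
$$\operatorname{Tor}^R_{j+1-n}(\operatorname{Tr}\Omega^jV,B)\cong(N_G)_{\mathfrak n_c}.$$
By Lemma 3.1, no nonzero element of this module is annihilated by $(\mathbf u)$. Now apply Proposition 2.1. ∎

## 4. Proof of Theorem B

The following lemma is essentially one direction of [GMP, Theorem 5.1]. We include a proof.

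**Lemma 4.1.** *Let $(R',\mathfrak m')$ be a one-dimensional CM local ring with a canonical module and an infinite residue field. Let $V$ be a finite birational extension of $R'$. If $V$ is Gorenstein and $\mathfrak m'=xV$ for some $x$, then $R'$ is almost Gorenstein.*

*Proof.* We may assume that $R'$ is not a discrete valuation ring. Then
$$R':\mathfrak m'=\mathfrak m':\mathfrak m'=V,$$
with colons taken in the total ring of fractions. That ring is Gorenstein, so we may realize the canonical module $\omega$ as a fractional ideal.

We have $\omega:\mathfrak m'\omega=R':\mathfrak m'=V$. By duality,
$$x\,\omega V=\mathfrak m'\omega=\omega:V,$$
and this is a canonical module of $V$. Since $V$ is Gorenstein, $\omega V$ is an invertible $V$-module.

For each of the finitely many maximal ideals $\mathfrak n$ of $V$, the module $\omega\cap\mathfrak n\omega V$ is a proper submodule of $\omega$ containing $\mathfrak m'\omega$. As the residue field is infinite, some $\xi\in\omega$ lies in none of these submodules. Then $\omega V=\xi V$. So $\xi$ is a nonzerodivisor, and
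$$\mathfrak m'\omega=x\xi V=\mathfrak m'\xi.$$
The cokernel of the injection $R'\xrightarrow{\xi}\omega$ is therefore annihilated by $\mathfrak m'$. Its multiplicity equals its number of generators. ∎

### 4.1. Reduction to complete rings

The rings $R$ and $\widehat R$ have the same modules of finite length, and $\Omega^j_{\widehat R}C\cong\widehat R\otimes_R\Omega^j_RC$. So both hypotheses of Theorem B pass to $\widehat R$. Conclusions (1) and (2) descend from $\widehat R$ to $R$, and (3) descends by (G2). We may therefore assume that $R$ is complete.

Suppose that $k$ is infinite and $R$ has finite syzygy type, with data $j$ and $G$. Replacing $G$ by a syzygy, we may take $j\ge d$. If $\operatorname{length}C\le\ell$, then $\mu(\Omega^jC)\le\ell\,\mu(\Omega^jk)$. By Krull–Schmidt, $\operatorname{add}G$ contains only finitely many isomorphism classes satisfying this bound. So $R$ is syzygy-discrete.

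In 4.2–4.5 we assume that $R$ is complete and syzygy-discrete. Finite residue fields are treated in 4.6.

### 4.2. The ring is reduced

Let $a\in R$ be nilpotent, and let $Q$ be any parameter ideal. Apply Proposition 3.2 to the finite extension $S=A[a/x^{n+1}]$, with $w=1$ and $v=x$. We get $x^nV\subseteq R'$. The image of $a$ in $R'\subseteq V$ therefore lies in $x^{n+1}V\subseteq xR'$, and so $a\in Q$. The intersection of all parameter ideals is zero, so $a=0$.

### 4.3. Choice of $S$

Let $Q$ be a parameter ideal, and now let $S$ be the integral closure of $A$ in $R_x$. It is finite over $A$, because $A$ is reduced and excellent.

If $\mathfrak p$ is a minimal prime of $xS$, then $S_{\mathfrak p}$ is a discrete valuation ring. To see this, write $\mathfrak p=(xS:_Sb)$. Then $b/x\notin S_{\mathfrak p}$ and $(b/x)\mathfrak pS_{\mathfrak p}\subseteq S_{\mathfrak p}$. Since $S_{\mathfrak p}$ is integrally closed in $(S_{\mathfrak p})_x$, the determinant trick excludes $(b/x)\mathfrak pS_{\mathfrak p}\subseteq\mathfrak pS_{\mathfrak p}$. Hence $\mathfrak pS_{\mathfrak p}$ is invertible.

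Let $Z$ be the set of primes of $S$ containing $x$ at which either $S$ is not regular or $\mathfrak mS$ is not principal. This set is closed and contains no minimal prime of $xS$. Since $S/xS$ is finite over $(R/Q)[\mathbf z]$, the image of $Z$ in $\operatorname{Spec}k[\mathbf z]$ is closed of dimension less than $n$. Choose a nonzero polynomial $f$ vanishing on this image, and take $c$ as in Proposition 3.2.

The ring $B$ is semilocal, and its maximal ideals lie over $\mathfrak n_c$, hence outside $Z$. So $B$ is regular and $\mathfrak mB$ is invertible. As $B$ is semilocal, we can write
$$\mathfrak mB=wB,\qquad x=vw.$$
By (a), $\mathbf u$ is a regular sequence at each maximal ideal of $B$. Together with Proposition 3.2, this gives
$$V\text{ is Gorenstein},\qquad xv^{\,n-1}V\subseteq R'.\tag{4.1}$$

### 4.4. Proof of (1)

Suppose that $a\mathfrak m^{n-1}\subseteq\overline{Q^{n+1}}$. Since $QA=xA$, the elements of $x^{-n-1}\overline{Q^{n+1}}$ are integral over $A$, and so lie in $S$. Thus $aw^{n-1}\in x^{n+1}B$, which gives $a\in x^2v^{n-1}B$. By (4.1), the image of $a$ in $R'\subseteq V$ lies in $xR'$. Hence $a\in Q$.

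### 4.5. Proof of (2) and (3)

Take $Q$ to be a minimal reduction of $\mathfrak m$. The elements of $x^{-1}\mathfrak m$ are then integral over $A$, so $\mathfrak mS=xS$. We may therefore take $w=x$ and $v=1$.

Let $\mathfrak m'$ be the maximal ideal of $R'$. By (4.1),
$$\mathfrak m'\subseteq\mathfrak mV=xV\subseteq R'.$$
By Nakayama's lemma, $1\notin xV$. Therefore
$$\mathfrak m'=xV.$$

It follows that $(\mathfrak m')^2=x\mathfrak m'$, so $\mathfrak m^2\subseteq Q$. The generators of $Q$ are part of a minimal generating set of $\mathfrak m$. Hence
$$e(R)=\operatorname{length}(R/Q)=1+\operatorname{edim}R-d.$$
With 4.2, this proves (2).

By (4.1) and Lemma 4.1, $R'=R/(\mathbf y)$ is almost Gorenstein. Applying (G1) $n$ times proves (3).

### 4.6. Finite residue fields

Suppose that $R$ is complete and of finite syzygy type, with data $j$ and $G$, and that $k$ is finite. We use the standard ascent argument for separable extensions (see [LW, Chapter 10]).

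Let $R_1$ be the strict henselization of $R$. It is a faithfully flat CM local extension with maximal ideal $\mathfrak mR_1$ and infinite residue field. It is a filtered union of finite étale local $R$-algebras.

Every $R_1$-module $C$ of finite length has the form $R_1\otimes_{R_0}C_0$, where $R_0$ is one of these algebras and $C_0$ has finite length. Since $R_0$ is separable over $R$, the $R_0$-linear map $R_0\otimes_RC_0\to C_0$ splits. So $C$ is a direct summand of $R_1\otimes_RC_0$, and
$$\Omega^j_{R_1}C\in\operatorname{add}(R_1\otimes_RG).$$

Thus $R_1$ has finite syzygy type, and it satisfies (1) and (2) by the case already proved. Assertion (1) and reducedness descend to $R$ by faithful flatness. The two rings have the same dimension, embedding dimension and multiplicity. So (1) and (2) hold for $R$.

### 4.7. Proof of (4)

Here $R$ is complete, with arbitrary residue field.

**Finite syzygy type implies an isolated singularity.** This is known [DKLO], and the proof is short. Syzygies of modules of finite length are locally free on the punctured spectrum. By Krull–Schmidt we may assume the same of $G$. Then some power $\mathfrak m^s$ annihilates the functor $\operatorname{Tor}^R_1(G,-)$.

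It follows that $\mathfrak m^s$ annihilates $\operatorname{Tor}^R_{j+1}(M,C)$ for all finitely generated $M$ and all $C$ of finite length. By Matlis duality, it annihilates all the modules $\operatorname{Ext}^{j+1}_R(M,C)$. For finitely generated $N$, completeness and the Mittag-Leffler condition give
$$\operatorname{Ext}_R^{j+1}(M,N)=\varprojlim_t\operatorname{Ext}_R^{j+1}(M,N/\mathfrak m^tN).$$
So $\mathfrak m^s$ annihilates this module too. Hence $R_{\mathfrak p}$ has finite global dimension for every prime $\mathfrak p\ne\mathfrak m$.

**Pseudo-rationality.** Assume now that $R$ has an isolated singularity. As $R$ is CM and $d\ge2$, it is a normal domain.

Call a proper birational morphism $W\to\operatorname{Spec}R$ with $W$ normal a *model*, and denote its closed fibre by $E$. By definition [LT], $R$ is pseudo-rational if the natural map
$$\delta_W:H^d_{\mathfrak m}(R)\longrightarrow H^d_E(W,\mathcal O_W)$$
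is injective for every model. We use two facts from [LT, §4]:

- regular local rings are pseudo-rational;
- $\delta_W$ is Matlis dual to the trace inclusion $\Gamma(W,\omega_W)\subseteq\omega_R$.

First let $W$ be the normalized blow-up of an $\mathfrak m$-primary ideal. Some power of this ideal has a reduction $Q=(t_1,\dots,t_d)$ [SH, Proposition 8.3.8], and $W$ is the normalized blow-up of $Q$. In the Čech complex of the $d$ standard affine charts, every class of $H^{d-1}(W,\mathcal O_W)$ is represented by a fraction $a/(t_1\cdots t_d)^s$ with $s\ge 1$ and
$$a\in\overline{Q^{ds}}=\overline{(t_1^s,\dots,t_d^s)^d}.$$
By (1), $a\in(t_1^s,\dots,t_d^s)$. So the first map in the exact sequence
$$H^{d-1}(W,\mathcal O_W)\longrightarrow H^{d-1}(W\setminus E,\mathcal O_W)=H^d_{\mathfrak m}(R)\xrightarrow{\ \delta_W\ }H^d_E(W,\mathcal O_W)$$
is zero. Thus $\delta_W$ is injective, and $\Gamma(W,\omega_W)=\omega_R$.

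Now let $W$ be any model. Regard $\omega_W$ as a subsheaf of the constant sheaf $\omega_R\otimes_R\operatorname{Frac}R$. It is reflexive, so it suffices to prove $\omega_R\subseteq\omega_{W,\zeta}$ for each point $\zeta\in W$ of codimension one. The stalk $\omega_{W,\zeta}$ depends only on the valuation ring $D=\mathcal O_{W,\zeta}$. Indeed, two models having $D$ as a local ring are dominated by a third that is isomorphic to both near that point.

If $\zeta$ lies over a prime $\mathfrak p\ne\mathfrak m$, the inclusion holds because the regular ring $R_{\mathfrak p}$ is pseudo-rational.

If $\zeta$ lies over $\mathfrak m$, write $D$ as a localization of $R[a_1/a_0,\dots,a_r/a_0]$ with all $a_i\in\mathfrak m$. Choose $s$ with $\mathfrak m^s\subseteq a_0D$. Then $D$ is a local ring of the normalized blow-up of the $\mathfrak m$-primary ideal $(a_0,\dots,a_r)+\mathfrak m^s$. The inclusion follows from the case already treated.

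This completes the proof of Theorem B. ∎

## 5. Consequences

### Proof of Theorem A

For $d\ge2$, both assertions follow from Theorem B. It remains to prove (1) for $d\le1$.

Let $d=0$. If $a,b\in\mathfrak m$ are linearly independent modulo $\mathfrak m^2$, then the cyclic modules $R/(a+\tilde cb)$, for $c\in k$, are pairwise non-isomorphic. So $\mathfrak m$ is principal, and $R$ is Gorenstein.

Let $d=1$. We use the necessity of the Drozd–Roĭter conditions [LW, Chapter 4]. They say that $R$ is reduced with finite normalization $\widetilde R$, that $e(R)=\mu(\widetilde R)\le3$, and that $(\mathfrak m\widetilde R+R)/R$ is cyclic.

We may assume that $R$ is not Gorenstein. Then $3\le\operatorname{edim}R\le e(R)\le3$, so $\mathfrak m^2=x\mathfrak m$ for a minimal reduction $(x)$ of $\mathfrak m$. Thus $V=x^{-1}\mathfrak m$ is a ring between $R$ and $\widetilde R$. Since $\mathfrak m\widetilde R=x\widetilde R$, the module
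$$\widetilde R/V\cong\mathfrak m\widetilde R/\mathfrak m\cong(\mathfrak m\widetilde R+R)/R$$
is cyclic. So the normalization of $V$ is generated by two elements as a $V$-module. The localizations of $V$ at its maximal ideals therefore have multiplicity at most two, and $V$ is Gorenstein. Lemma 4.1 now applies. ∎

### Proof of Corollary C

Let $Q$ be a minimal reduction of $\mathfrak m$. It suffices to show that the maximal ideal of $R/Q$ is principal.

If $d\ge2$, Theorem B gives $\mathfrak m^2\subseteq Q$. So $\mathfrak m/Q$ lies in the one-dimensional socle of $R/Q$, as required. If $d=0$, use the family $R/(a+\tilde cb)$ above.

For $d=1$ we use the classical parameter count of Drozd and Roĭter. Write $Q=(x)$, and put $V=R[x^{-1}\mathfrak m]$. Then $D=V/\mathfrak mV=V/xV$ is a $k$-algebra of dimension $e=e(R)$.

The two-dimensional subspaces $L\subseteq D$ containing $1$ are parametrized by $\mathbb P^{e-2}(k)$. The preimage $M_L\subseteq V$ of $L$ is a maximal CM module with $M_LV=V$. An isomorphism $M_L\to M_{L'}$ is therefore multiplication by a unit $a$ of $V$. Its image $\bar a$ in $D$ satisfies $\bar a\in L'$ and $L=\bar a^{-1}L'$.

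So each isomorphism class lies in the image of a rational map $\mathbb P^1\dashrightarrow\mathbb P^{e-2}$. If $e\ge4$, countably many such images cannot cover $\mathbb P^{e-2}(k)$. Hence $e\le3$. The Gorenstein ring $R/Q$ then has length at most three, so its maximal ideal is principal. ∎

### Families of modules

Theorem B also gives a statement of Brauer–Thrall type.

**Corollary 5.1.** *Let $d\ge2$ and let $k$ be infinite. Suppose that $\widehat R$ is not almost Gorenstein, or that $R$ does not have minimal multiplicity. Then, for some integer $b$, there are at least $|k|$ pairwise non-isomorphic indecomposable maximal CM modules with at most $b$ generators.*

*Proof.* Otherwise, for every $b$ there are fewer than $|k|$ maximal CM modules with at most $b$ generators. Since $\mu(\Omega^dC)\le\operatorname{length}(C)\,\mu(\Omega^dk)$, the ring $R$ is then syzygy-discrete, and so is $\widehat R$. This contradicts Theorem B. ∎

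### Sharpness

1. The residue field must be infinite in Theorem A(1). The ring $\mathbb F_2[[X,Y,Z]]/(XY,YZ,ZX)$ has finite CM type but is not almost Gorenstein [GTT, Remark 3.5].
2. Theorem B needs $d\ge2$. The ring $\mathbb C[[t^3,t^7,t^8]]$ has finite syzygy type but is not almost Gorenstein (see [K]). The ring $\mathbb C[[t^3,t^4]]$ has finite CM type but not minimal multiplicity.
3. The exponent $d-2$ in Theorem B(1) cannot be raised for any singular ring with infinite residue field. For a minimal reduction $Q$ of $\mathfrak m$, one has $\mathfrak m\subseteq\overline{Q^d}:\mathfrak m^{d-1}$.
4. Syzygy-discreteness alone does not imply pseudo-rationality. The ring $\mathbb C[[X,Y,Z]]/(XY)$ has countable CM type [BGS] and is not normal.
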